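\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{SP}{Spectral Property}
\newtheorem*{TS}{Threshold Solutions}
\newtheorem*{BA}{Bootstrap Assumption}
\newtheorem*{keywords}{Keywords}
\newtheorem*{MSC}{MSC2020}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Global dynamics near multi-solitary waves\\ for the nonlinear Klein-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the focusing cubic Klein-Gordon equation in $\R^3$, with no damping and no symmetry assumption. We prove that a solution starting near a sum of receding ground state solitons either blows up in finite time or converges, in the energy space, to a free wave plus a subfamily of the solitons. Every subfamily occurs. The perturbation may be complex-valued, and it may have large energy provided it is dispersed. The same dichotomy holds near two slow real solitons of opposite signs, whether they recede or collide. The proof combines a local decay estimate around several moving solitons, modulation theory and an induction on the number of solitons.
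\end{abstract}

\begin{keywords}
Klein-Gordon equation, multi-soliton, soliton resolution, blow-up
\end{keywords}

\begin{MSC}
35L71, 35B40, 35B44, 35C08, 37K40.
\end{MSC}

\section{Introduction}

The subject of this paper is the large time behavior of solutions $u:\R\times\R^3\to\mathbb C$ of
\begin{equation}\label{eq:nlkg}\tag{\textsc{nlkg}}
u_{tt}-\Delta u+u-|u|^2u=0.
\end{equation}
This is the basic model of a scalar field with an attractive self-interaction. We write $U=(u,u_t)$ and work in the energy space $\cH=H^1\times L^2$, with norm $\|\cdot\|$. The free Klein-Gordon group on $\cH$ is denoted by $S(t)$.

Let $Q$ be the positive radial solution of $-\Delta Q+Q=Q^3$. For $|\omega|<1$ put $\varphi_\omega=\sqrt{1-\omega^2}\,Q(\sqrt{1-\omega^2}\,\cdot)$. Then $e^{i\omega t}\varphi_\omega$ is a \emph{standing wave}. Its Lorentz transforms are the \emph{solitons}
\[
e^{i\frac\omega\gamma t+i\theta}\,\Phi_{\omega,v}(x-vt-y),\qquad |v|<1,\quad \gamma=(1-|v|^2)^{-1/2},
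\]
whose profiles $\Phi_{\omega,v}\in\cH$ are recalled in~\eqref{eq:profile}. We abbreviate $\Phi_v=\Phi_{0,v}$. For the cubic power in dimension three, all these solitons are unstable~\cite{Sh85,ShSt85}.

We say that a solution \emph{resolves into the solitons} $(\omega_j^+,v_j^+)_{j\in J}$ if it is global forward in time and
\begin{equation}\label{eq:resolution}
\lim_{t\to+\infty}\Big\|U(t)-\sum_{j\in J}e^{i\theta_j(t)}\Phi_{\omega_j^+,v_j^+}(\cdot-y_j(t))-S(t)\Gamma^+\Big\|=0
\end{equation}
for some $\Gamma^+\in\cH$, some phases, and some paths with $y_j(t)/t\to v_j^+$ and $|y_j(t)-y_k(t)|\to\infty$ for $j\ne k$. When $J$ is empty, the solution \emph{scatters}. The soliton resolution conjecture predicts a behavior of this kind for generic global solutions. It is widely open for~\eqref{eq:nlkg}.

For real solutions, the dynamics is understood up to energies slightly above that of one soliton. Below the ground state, solutions scatter or blow up~\cite{PaSa75,IMN11}. Slightly above it, Nakanishi and Schlag~\cite{NS1,NS2,NS3} proved that a solution scatters, blows up, or resolves into one soliton.

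Multi-solitons are solutions which converge to a sum of solitons. For Klein-Gordon equations they were constructed by Bellazzini, Ghimenti and Le Coz~\cite{BGL} from stable standing waves, by C\^ote and Mu\~noz~\cite{CoMu} from unstable ground states, and by C\^ote and Martel~\cite{CoMa} from excited states. The closest work to ours is that of Chen and Jendrej~\cite{CJ1,CJ2}, on real solutions of~\eqref{eq:nlkg}. They classify the multi-solitons. They also prove that a solution which stays forever near a well-separated sum of $N$ solitons resolves into $N$ solitons, and that such solutions form a manifold of codimension $N$.

These results leave open the fate of the solutions off that manifold, that is, of almost all solutions near a multi-soliton. When a damping term is added, this question was answered near two solitons by Ishizuka and Nakanishi~\cite{IN}; see also~\cite{CMY} for the damped equation on the line. Without damping there is a further difficulty. A soliton which disintegrates leaves behind radiation of large energy. This radiation never disappears, and it later reaches the other unstable solitons.

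We determine the dynamics in a full neighborhood of any receding multi-soliton of zero frequencies. With $X^r=L^r\times W^{-1,r}$, we measure the dispersive size of $\Gamma\in\cH$ by
\[
[\Gamma]:=\|S(t)\Gamma\|_{L^2(\R_+,X^6)}+\|S(t)\Gamma\|_{L^3(\R_+,X^6)}+\|S(t)\Gamma\|_{L^\infty(\R_+,X^4)}.
\]
One has $[\Gamma]\le C\|\Gamma\|$, and $[S(t)\Gamma]\to0$ as $t\to+\infty$ for every $\Gamma\in\cH$. So $[\Gamma]$ is small for a small perturbation, and also for a large wave which has had time to spread.

\begin{theorem}\label{thm:1}
Let $v_1,\dots,v_N\in\R^3$ with $|v_j|<1$, and let $c,M,\eta>0$. There exists $\eps>0$ with the following property. Let $U$ be a solution of~\eqref{eq:nlkg} such that
\begin{equation}\label{eq:O}\tag{O}
\begin{gathered}
U(0)=\sum_{j=1}^Ne^{i\theta_j}\Phi_{v_j}(\cdot-y_j)+\Gamma,\qquad[\Gamma]\le\eps,\\
|y_j-y_k+t(v_j-v_k)|\ge\frac1\eps+ct\qquad\text{for all }t\ge0\text{ and }j\ne k,
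\end{gathered}
\end{equation}
and $\|\Gamma\|\le M$. Then either $U$ blows up in finite positive time, or there is $J\subset\{1,\dots,N\}$ such that $U$ resolves into solitons $(\omega_j^+,v_j^+)_{j\in J}$ with $|\omega_j^+|+|v_j^+-v_j|\le\eta$.
\end{theorem}

For real solutions all the $\omega_j^+$ vanish. For complex solutions, the limit objects are boosted standing waves. The next result needs no assumption on the relative motion.

\begin{theorem}\label{thm:2}
Let $M,\eta>0$. There exists $\eps>0$ with the following property. Let $U$ be a real-valued solution such that
\begin{equation}\label{eq:R}\tag{R}
U(0)=\big(Q(\cdot-y_1)-Q(\cdot-y_2),0\big)+\Gamma,\qquad[\Gamma]\le\eps,\qquad|y_1-y_2|\ge\frac1\eps,
\end{equation}
and $\|\Gamma\|\le M$. Then either $U$ blows up in finite positive time, or it resolves into at most two solitons, with zero frequencies and speeds at most $\eta$.
\end{theorem}

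Small velocities can be absorbed in $\Gamma$, and $|y_1-y_2|$ has no upper bound. Theorem~\ref{thm:2} thus describes the outcome of every slow collision of two solitons of opposite signs. If $\|\Gamma\|$ is small, it applies in both time directions.

No alternative can be removed from Theorem~\ref{thm:1}.

\begin{theorem}\label{thm:3}
Let $N\ge1$, let $v_j,c,\eta$ be as in Theorem~\ref{thm:1}, and let $\eps'>0$. If the separation condition in~\eqref{eq:O} holds with $\eps$ small enough, then blow-up, and resolution with any prescribed set $J$, each occur for some $\Gamma$ with $\|\Gamma\|\le\eps'$.

Similarly, if $|y_1-y_2|$ is large in~\eqref{eq:R}, there is a real $\Gamma$ with $\|\Gamma\|\le\eps'$ for which $U$ resolves into two solitons in both time directions.
\end{theorem}

Since large radiation is allowed, Theorem~\ref{thm:1} also gives information far from the multi-solitons.

\begin{corollary}
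\emph{(i)} Let $U$ be global forward in time. Assume that $v_1,\dots,v_N$ are distinct, that $\Gamma\in\cH$, and that along some sequence $t_n\to+\infty$
\[
U(t_n)-\sum_{j=1}^Ne^{i\theta_{j,n}}\Phi_{v_j}(\cdot-y_{j,n})-S(t_n)\Gamma\to0\ \text{ in }\cH,\qquad y_{j,n}/t_n\to v_j.
\]
Then $U$ resolves into the solitons $(0,v_j)_{1\le j\le N}$.

\emph{(ii)} The real-valued data whose solution blows up in finite positive time, or resolves into solitons with distinct velocities, form an open subset of the real energy space.
\end{corollary}

\begin{remark}
The restriction to the cubic power in $\R^3$ and to zero reference frequencies comes mainly from two known results which we use: the absence of internal modes, and the behavior of the two threshold solutions. Both are stated in Section~\ref{sec:context}. We do not treat solitons of the same sign with the same velocity, which attract each other.
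\end{remark}

The proof follows the solution until one of the unstable modes reaches a fixed size. If this never happens, no soliton is lost. The uniform estimates needed for this (Proposition~\ref{prop:uniform}) involve $[\Gamma]$ but not $\|\Gamma\|$. If it does happen, a compactness argument shows that each soliton is then on its own unstable manifold, up to a vanishing error. Each of these pieces is a soliton, or blows up, or scatters. Blow-up of one piece forces blow-up of the whole solution. The pieces which scatter become part of $\Gamma$, and we start again with fewer solitons. No one-pass theorem for multi-solitons is needed.

Several tools are borrowed. The modulation and ejection analysis follows~\cite{NS2}. Treating a moving potential by perturbation of an integral equation, after a finite rank modification, is an idea of Beceanu~\cite{Be11}, also used in~\cite{NS2}. Strichartz estimates with several moving potentials were first proved in~\cite{CJ1}. We need a different form, for which we give a short independent proof. The a priori bound of Lemma~\ref{lem:apriori} adapts an argument of Cazenave~\cite{Ca85}, and the shooting argument is that of~\cite{CMM,CoMu}.

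Section~\ref{sec:context} collects notation and known results. In Section~\ref{sec:proof} we prove the theorems, assuming two propositions. Section~\ref{sec:linear} studies the linearized flow, Section~\ref{sec:modulation} sets up the modulation, and Section~\ref{sec:uniform} proves the uniform estimates. The Appendix contains the a priori bound and the Lorentz transform of the threshold solutions.

\section{Mathematical context}\label{sec:context}

We regard $\cH$ as a real Hilbert space. The first components of vectors $U,W,\Upsilon,\Xi$ are written $u,w,\upsilon,\xi$, and $\|\cdot\|_r$ is the norm of $L^r(\R^3)$. With $f(u)=|u|^2u$, the equation reads
\[
\partial_tU=AU+(0,f(u)),\qquad A=\begin{pmatrix}0&1\\\Delta-1&0\end{pmatrix},\qquad S(t)=e^{tA}.
\]
The symplectic form is $\Omega(U,W)=\Re\int(U_1\overline{W_2}-U_2\overline{W_1})$. For $g=(\theta,y)\in\R\times\R^3$ we set $gU=e^{i\theta}U(\cdot-y)$. This group action is unitary, commutes with the flow and preserves $[\,\cdot\,]$.

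\paragraph{Cauchy theory.} The map $f:H^1\to L^2$ is smooth. The Cauchy problem is therefore locally well posed in $\cH$, and $\|U(t)\|\to\infty$ at a finite maximal time. Regularity persists, the speed of propagation is one, and the energy $E(U)=\frac12\|U\|^2-\frac14\|u\|_4^4$ is conserved. By Rellich's theorem, a sequence of solutions bounded in $\mathcal C(I,\cH)$ has a subsequence which converges weakly, at each time, to a solution.

Solutions of $\partial_tU=AU+F$ satisfy the Strichartz estimates (see~\cite{KT,NS3})
\begin{equation}\label{eq:strichartz}
\|U\|_{L^\infty\cH}+\|U\|_{L^2X^6}+\|U\|_{L^3X^6}+\|u\|_{L^5L^{10}}\le C\big(\|U(0)\|+\|F\|_{L^1\cH}\big).
\end{equation}
In particular, a solution with $[U(0)]$ small scatters, and $[U(t)]\to0$ for every scattering solution. If $\Gamma_n$ is bounded and $[\Gamma_n]\to0$, then $g_nS(t_n)\Gamma_n\rightharpoonup0$ for all $g_n$ and all $t_n\ge0$.

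The following bound is proved in the Appendix.

\begin{lemma}\label{lem:apriori}
If $U$ exists on $[0,T+1]$ and $\|U(0)\|\le M$, then $\sup_{[0,T]}\|U(t)\|\le C(M,T)$. Consequently, if $U_n(0)\rightharpoonup W(0)$ and $W$ blows up in finite positive time, then so does $U_n$ for large $n$.
\end{lemma}

\begin{lemma}[Superposition]\label{lem:superposition}
Let $W_1,\dots,W_N$ be solutions on $[0,R]$. Let $g_{j,n}=(\theta_{j,n},y_{j,n})$ with $|y_{j,n}-y_{k,n}|\to\infty$ for $j\ne k$, and let $[\Gamma_n]\to0$. For large $n$, the solution $U_n$ with data $\sum_jg_{j,n}W_j(0)+\Gamma_n$ exists on $[0,R]$, and
\[
\sup_{t\in[0,R]}\Big\|U_n(t)-\sum_jg_{j,n}W_j(t)-S(t)\Gamma_n\Big\|\to0.
\]
The convergence is uniform when the $W_j$ vary in compact subsets of $\mathcal C([0,R],\cH)$.
\end{lemma}

\begin{proof}
Let $z_n$ and $r_n$ be the first components of $S(t)\Gamma_n$ and of the remainder. Then $r_n$ has zero data and
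\begin{equation}\label{eq:remainder}
(\partial_t^2-\Delta+1)r_n=f\Big(\sum_jg_{j,n}w_j+z_n+r_n\Big)-\sum_jf(g_{j,n}w_j).
\end{equation}
By H\"older's inequality in $L^3L^6$, the terms without $r_n$ tend to $0$ in $L^1L^2$. The other terms are bounded in $L^2$ by $C(\sum_j\|w_j\|_6^2+\|z_n\|_6^2+\|r_n\|_6^2)\|r_n\|_6$. We conclude by applying~\eqref{eq:strichartz} on finitely many intervals on which the $L^3L^6$ norms of the $w_j$ are small.
\end{proof}

\paragraph{Solitons.} Let $\Lambda_v$ be the dilation by $\gamma$ in the direction of $v$. The profiles are (see~\cite{BGL})
\begin{equation}\label{eq:profile}
\Phi_{\omega,v}(x)=e^{-i\gamma\omega v\cdot x}\big(\varphi_\omega,\ \gamma(i\omega\varphi_\omega-v\cdot\nabla\varphi_\omega)\big)(\Lambda_vx).
\end{equation}
For $p=(\theta,y,\omega,v)\in\R^8$ we put
\[
\Phi(p)=e^{i\theta}\Phi_{\omega,v}(\cdot-y),\qquad\Theta(p)=(\omega/\gamma,v,0,0),\qquad B(p)U=\big(0,f'(\Phi(p)_1)u\big).
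\]
The soliton equation is $A\Phi+(0,f(\Phi_1))=\Theta\cdot\partial_p\Phi$. Differentiating it in a coordinate $p^k$ gives
\begin{equation}\label{eq:tangent}
(A+B(p))\partial_k\Phi=\Theta\cdot\partial_p\partial_k\Phi+\partial_k\Theta\cdot\partial_p\Phi.
\end{equation}

The matrix $\Omega(\partial_k\Phi,\partial_l\Phi)$ is invertible for $\omega=0$. Indeed, $\Omega(\partial_\theta\Phi,\cdot)$ and $\Omega(\partial_y\Phi,\cdot)$ are, up to sign, the differentials of the charge and of the momentum. On the solitons these quantities equal $\omega\|\varphi_\omega\|_2^2$ and $\gamma vE(\Phi_{\omega,0})$, again up to sign. They do not depend on $(\theta,y)$, and their Jacobian in $(\omega,v)$ is invertible at $\omega=0$.

\paragraph{Linearized operators.} Linearizing at $Q$ gives $L_+=-\Delta+1-3Q^2$ for the real part and $L_-=-\Delta+1-Q^2$ for the imaginary part.

\begin{SP}
The operator $L_+$ has exactly one negative eigenvalue $-\nu^2$, which is simple, with eigenfunction $Y$. Its kernel is spanned by $\nabla Q$. The operator $L_-$ is nonnegative and its kernel is spanned by $Q$. Neither operator has an eigenvalue in $(0,1]$ or a resonance at $1$. At energies larger than $1$, neither has a nonzero outgoing or incoming solution.
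\end{SP}

The statements on the nonpositive spectrum are in~\cite{We85,Kw89}, and the last one is in~\cite{Ag75}. The statement on $(0,1]$ was checked numerically in~\cite{DS}. It was proved in~\cite{CHS} for radial functions and in~\cite{LY} in general.

In the frame moving with $\Phi_v$, the linearized flow is generated by
\[
\cL_v=A+v\cdot\nabla+B_v,\qquad B_v=B(0,0,0,v).
\]
This operator is antisymmetric for $\Omega$. By~\eqref{eq:tangent}, the span $\mathcal Z_v$ of the vectors $\partial_k\Phi(0,0,0,v)$ is invariant and $\cL_v^2=0$ on it.

Let $Y_v^\pm$ be the data at $t=0$ of the Lorentz transforms of $e^{\pm\nu t}Y$. Since $|Y|\le Ce^{-\sqrt{1+\nu^2}|x|}$, they decay exponentially. They satisfy $\cL_vY_v^\pm=\pm\nu_vY_v^\pm$ with $\nu_v=\nu/\gamma$, so they are $\Omega$-orthogonal to $\mathcal Z_v$. By Lorentz invariance, $\Omega(Y_v^+,Y_v^-)=-2\nu\|Y\|_2^2$. We define
\[
a_v(U)=\frac{\Omega(U,Y_v^-)}{\Omega(Y_v^+,Y_v^-)},\qquad\Pi_vU=\Pi_v^0U+a_v(U)Y_v^+,
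\]
where $\Pi_v^0$ is the $\Omega$-orthogonal projection on $\mathcal Z_v$. The projection $\Pi_v$ commutes with $\cL_v$.

Our only nonlinear input is the following result of Nakanishi and Schlag~\cite{NS1,NS3}, which builds on~\cite{DM}.

\begin{TS}
There are real radial solutions $W^\pm$ of~\eqref{eq:nlkg} which converge exponentially to $(Q,0)$ as $t\to-\infty$, such that $W^+$ blows up in finite positive time and $W^-$ scatters.
\end{TS}

\section{Resolution near multi-solitons}\label{sec:proof}

In this section we prove the theorems from two propositions. The first is proved in Section~\ref{sec:linear}.

\begin{proposition}[Unstable Orbits]\label{prop:orbits}
Let $|v|<1$.

\emph{(i)} Let $W$ be a solution such that $W(t)-\Phi_v(\cdot-vt)$ tends to $0$ exponentially in $\cH$ as $t\to-\infty$. Then $W$ is this soliton, or it blows up in finite positive time, or it scatters. All three cases occur.

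\emph{(ii)} There is a continuous curve $\mathcal W_v(b)=\Phi_v+bY_v^++O(b^2)$, defined for small real $b$, such that the solution with data $\mathcal W_v(b)$ satisfies $\|W(t)-\Phi_v(\cdot-vt)\|\le C|b|$ for all $t\le0$.
\end{proposition}

In case~\eqref{eq:R} we set $N=2$, $v_1=v_2=0$, $\theta_1=0$ and $\theta_2=\pi$. In both cases we write
\[
g_j=(\theta_j,y_j),\qquad p_j=(g_j,0,v_j),\qquad\nu_j=\nu_{v_j},\qquad\nu_\star=\min_j\nu_j.
\]
We shall decompose the solution as
\begin{equation}\label{eq:decomposition}
U(t)=\sum_{j=1}^N\Phi(\tilde p_j(t))+\Upsilon(t),\qquad\Omega\big(\Upsilon,\partial_p\Phi(\tilde p_j)\big)=0\quad\text{for all }j,
\end{equation}
with parameters $\tilde p_j=(\tilde g_j,\tilde\omega_j,\tilde v_j)$ and $\tilde g_j=(\tilde\theta_j,\tilde y_j)$. The unstable coordinates and the minimal distance are
\[
a_j=a_{v_j}(\tilde g_j^{-1}\Upsilon),\qquad a=(a_1,\dots,a_N),\qquad D=\min_{j\ne k}|\tilde y_j-\tilde y_k|.
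\]
The second proposition is proved in Section~\ref{sec:uniform}.

\begin{proposition}[Uniform Estimates]\label{prop:uniform}
There exist $C>0$ and $0<\eps_0<\delta_0$, depending only on the $v_j$ and on $c$, with the following property. Assume~\eqref{eq:O} or~\eqref{eq:R} with $\eps\le\eps_0$. Then there is $T\in(0,+\infty]$ such that $U$ has a decomposition~\eqref{eq:decomposition} up to time $T$, with $\mathcal C^1$ parameters depending continuously on $\Gamma$. We have $|a|<\delta_0$ on $[0,T)$, and $|a(T)|=\delta_0$ if $T$ is finite. Initially,
\begin{equation}\label{eq:initial}
|\tilde p_j(0)-p_j|+|a_j(0)-a_{v_j}(g_j^{-1}\Gamma)|\le C\sum_k|\Omega(\Gamma,\partial_p\Phi(p_k))|\le C\eps.
\end{equation}
Up to time $T$,
\begin{gather}
\|\Upsilon(t)-S(t)\Gamma\|+\sum_j\big(|\tilde\omega_j|+|\tilde v_j-v_j|+|\partial_t\tilde\theta_j|+|\partial_t\tilde y_j-v_j|\big)\le C(\eps+|a(t)|),\label{eq:uniform}\\
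|\partial_ta_j-\nu_ja_j|\le C(\eps+|a(t)|)^2,\label{eq:ode}\\
D\ge\frac1{2\eps}+\frac{ct}2\ \text{ in case~\eqref{eq:O}},\qquad e^{-2D}\le C(\eps+|a(t)|)\ \text{ in case~\eqref{eq:R}}.\label{eq:distance}
\end{gather}
If $T=+\infty$, then $U$ resolves into the $N$ solitons $\lim_{t\to+\infty}(\tilde\omega_j,\tilde v_j)$.
\end{proposition}

We may take $\delta_0$ as small as we wish. Then~\eqref{eq:ode} gives $\partial_t|a|\ge\frac{\nu_\star}2|a|-C\eps^2$. Hence
\begin{equation}\label{eq:ejection}
|a(t)|\le\delta_0e^{-\nu_\star(T-t)/2}+C\eps^2,
\end{equation}
where the first term is absent if $T=+\infty$. We now describe the solution at the exit time.

\begin{lemma}[Compactness]\label{lem:compact}
Let $U_n$ satisfy~\eqref{eq:O} or~\eqref{eq:R} with $\eps_n\to0$ and $\|\Gamma_n\|\le M$. Assume that the times $T_n$ are finite. Then, along a subsequence,
\begin{equation}\label{eq:profiles}
U_n(T_n)=\sum_{j=1}^Nh_{j,n}W_j(0)+S(T_n)\Gamma_n+o(1)\quad\text{in }\cH.
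\end{equation}
Here $h_{j,n}$ differs from $\tilde g_{j,n}(T_n)$ by a fixed group element, and $D_n(T_n)\to\infty$. Each $W_j$ is a solution as in Proposition~\ref{prop:orbits}(i), with $v=v_j$, and at least one $W_j$ is not a soliton.
\end{lemma}

\begin{proof}
\emph{Step 1: Weak limits.} By~\eqref{eq:initial} and~\eqref{eq:ode}, $T_n\to\infty$. By~\eqref{eq:ejection}, for each fixed $t\le0$ the left-hand side of~\eqref{eq:uniform} at time $T_n+t$ is at most $Ce^{\nu_\star t/2}+o(1)$.

In case~\eqref{eq:O}, $D_n(T_n)\to\infty$ by~\eqref{eq:distance}. In case~\eqref{eq:R}, \eqref{eq:distance} gives $D_n(T_n+t)\ge\nu_\star|t|/4-C$ for large $n$. Integrating~\eqref{eq:uniform} gives $|D_n(T_n)-D_n(T_n+t)|\le C$. Since $t$ is arbitrary, $D_n(T_n)\to\infty$ again.

The solutions $U_n$ are uniformly bounded on $[0,T_n]$. Along a subsequence, for every $t\le0$,
\[
\tilde g_{j,n}(T_n)^{-1}U_n(T_n+t)\rightharpoonup W_j(t),\qquad\tilde g_{j,n}(T_n)^{-1}\tilde g_{j,n}(T_n+t)\to k_j(t).
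\]
The free wave and the other solitons vanish in this weak limit. Therefore $\|W_j(t)-k_j(t)\Phi_{v_j}\|\le Ce^{\nu_\star t/2}$. Moreover $k_j(t)-(0,v_jt)$ converges exponentially as $t\to-\infty$. After applying a fixed group element, $W_j$ is as in Proposition~\ref{prop:orbits}(i). This defines $h_{j,n}$.

Suppose that $W_j$ is a soliton. The weak limit of $\tilde g_{j,n}^{-1}\Upsilon_n$ at time $T_n$ is then of the form $\Phi(p')-\Phi(p)$. It has norm $O(\delta_0)$ and is $\Omega$-orthogonal to $\partial_p\Phi(p)$. Since $\Omega(\partial_k\Phi,\partial_l\Phi)$ is invertible, it vanishes, and $a_{j,n}(T_n)\to0$. This cannot happen for every $j$, because $|a_n(T_n)|=\delta_0$.

\emph{Step 2: Strong convergence.} Fix a large $R$. For $t\in[-R,0]$ put
\[
\mathcal R_n(t)=U_n(T_n+t)-\sum_jh_{j,n}W_j(t)-S(T_n+t)\Gamma_n.
\]
By Step 1, $\|\mathcal R_n(-R)\|\le Ce^{-\nu_\star R/2}+o(1)$. The first component $r_n$ solves an equation of the form~\eqref{eq:remainder}, and it is bounded in $L^\infty H^1\cap L^5L^{10}$ by~\eqref{eq:strichartz}.

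For each $j$ and $t$ we have $h_{j,n}^{-1}r_n(t)\rightharpoonup0$. By Rellich's theorem and interpolation, $h_{j,n}^{-1}r_n\to0$ in $L^3([-R,0],L^6_{\rm loc})$. Since $w_j\in L^3([-R,0],L^6)$, all the terms of~\eqref{eq:remainder} other than $f(r_n)$ tend to $0$ in $L^1L^2$. Hence, on every interval $[-R,t]$ with $t\le0$,
\[
\|\mathcal R_n\|_{L^\infty\cH}+\|r_n\|_{L^3L^6}\le Ce^{-\nu_\star R/2}+C\|r_n\|_{L^3L^6}^3+o(1),
\]
with $C$ independent of $R$. By continuity in $t$, $\limsup_n\|\mathcal R_n(0)\|\le Ce^{-\nu_\star R/2}$. Letting $R\to\infty$ proves~\eqref{eq:profiles}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:1} and~\ref{thm:2}]
We prove Theorem~\ref{thm:1} by induction on $N$. The case $N=0$ follows from~\eqref{eq:strichartz}. The induction step also proves Theorem~\ref{thm:2}, once Theorem~\ref{thm:1} is known for $N\le1$.

Suppose that the statement fails. There are then forward global solutions $U_n$, satisfying the assumptions with $\eps_n\to0$, which do not resolve as claimed. If $T_n=+\infty$, then $U_n$ resolves into $N$ solitons. By~\eqref{eq:uniform} and~\eqref{eq:ejection}, their parameters are within $C\eps_n$ of $(0,v_j)$. So $T_n$ is finite for large $n$, and Lemma~\ref{lem:compact} applies.

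Since $h_{j,n}^{-1}U_n(T_n)\rightharpoonup W_j(0)$, Lemma~\ref{lem:apriori} shows that no $W_j$ blows up. Let $J'$ be the set of $j$ for which $W_j$ is a soliton. It has fewer than $N$ elements, and $W_j$ scatters for $j\notin J'$. Let $\eps'$ be given by the induction hypothesis for the velocities $(v_j)_{j\in J'}$, the same $c$ and $\eta$, and the bound
\[
M'=M+1+\sum_{j\notin J'}\sup_{t\ge0}\|W_j(t)\|.
\]
Choose $R$ such that $\sum_{j\notin J'}[W_j(R)]\le\eps'/2$. By~\eqref{eq:profiles} and Lemma~\ref{lem:superposition},
\begin{gather*}
U_n(T_n+R)=\sum_{j\in J'}h_{j,n}\Phi_{v_j}(\cdot-v_jR)+\Gamma_n',\\
\Gamma_n'=\sum_{j\notin J'}h_{j,n}W_j(R)+S(T_n+R)\Gamma_n+o(1).
\end{gather*}
For large $n$ we have $\|\Gamma_n'\|\le M'$ and $[\Gamma_n']\le\eps'$.

It remains to check the separation condition. In case~\eqref{eq:R}, at most one soliton is left. In case~\eqref{eq:O}, integrating~\eqref{eq:uniform} and using~\eqref{eq:ejection} shows that the new positions $y'_{j,n}$ are within $C+C\eps_nT_n$ of $y_{j,n}+v_j(T_n+R)$. Hence, for large $n$ and all $t\ge0$,
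\[
|y'_{j,n}-y'_{k,n}+t(v_j-v_k)|\ge\frac1{\eps_n}+c(T_n+t)-C-C\eps_nT_n\ge\frac1{\eps'}+ct.
\]
The induction hypothesis applies at time $T_n+R$, and $U_n$ resolves as claimed. This is a contradiction.

Finally, if $U$ is real, the profiles in~\eqref{eq:resolution} are weak limits of real functions, so their frequencies vanish.
\end{proof}

\begin{proof}[Proof of the Corollary]
(i) For large $n$, $U(t_n)$ satisfies~\eqref{eq:O} with $c=\min_{j\ne k}|v_j-v_k|$ and an arbitrarily small $\eps$. By Theorem~\ref{thm:1}, $U$ resolves into at most $N$ solitons. Translate~\eqref{eq:resolution} at time $t_n$ by $y_{j,n}$ and take weak limits. This shows that each $(0,v_j)$ is among them.

(ii) Blow-up is an open condition by Lemma~\ref{lem:apriori}. If a real solution resolves with distinct velocities, it satisfies~\eqref{eq:O} at some large time, with $\eps$ as small as we wish. So do nearby solutions, by continuity of the flow. We apply Theorem~\ref{thm:1} with $\eta$ small enough to keep the velocities distinct.
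\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
\emph{Step 1: Shooting.} Let $\delta$ be small. Let $\Gamma_b$ depend continuously on $b\in\R^N$, $|b|\le2\delta$. Assume that~\eqref{eq:O} or~\eqref{eq:R} holds with $\eps=O(\delta)$, and that $|a(0)-b|\le\delta/2$. We claim that for some $b$ we have $|a(t)|<\delta$ for all $t$, so that $T=+\infty$.

Otherwise, let $t_b$ be the first time at which $|a|\ge\delta$. By~\eqref{eq:ode}, $\partial_t|a|>0$ when $|a|=\delta$, so $t_b$ is continuous in $b$. The map $b\mapsto a(t_b)$ is continuous and does not vanish. On the sphere $|b|=2\delta$ we have $t_b=0$, so the map is within $\delta/2$ of the identity there. This contradicts Brouwer's theorem.

\emph{Step 2: Case~\eqref{eq:O}.} By Proposition~\ref{prop:orbits}(i), there are data arbitrarily close to each $\Phi_{v_j}$ which blow up, and others which scatter. Replace $\Phi_{v_1}$ by data of the first kind. By Lemma~\ref{lem:apriori}, the solution blows up when the separation is large.

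Now fix $J$ and a small $\delta$. For $j\notin J$, take a scattering solution $W_j$ with $\|W_j(0)-\Phi_{v_j}\|\le\delta$, and choose $R$ such that $[W_j(R)]\le\delta^2$ for these $j$. For $j\in J$, let $W_j$ be the solution with $W_j(R)=\mathcal W_{v_j}(b_j)(\cdot-v_jR)$, where $b\in\R^J$ and $|b|\le2\delta$. Then $\|W_j(0)-\Phi_{v_j}\|\le C\delta$.

Take $U_b(0)=\sum_jg_jW_j(0)$. By Lemma~\ref{lem:superposition}, if the separation is large, then for all such $b$
\[
U_b(R)=\sum_{j\in J}g_j(\Phi_{v_j}+b_jY_{v_j}^+)(\cdot-v_jR)+\Gamma_b',\qquad[\Gamma_b']\le C\delta^2.
\]
Since $Y_{v_j}^+$ is $\Omega$-orthogonal to $\mathcal Z_{v_j}$, \eqref{eq:initial} gives $a=b+O(\delta^2)$ at time $R$. By Step 1, one of the solutions $U_b$ resolves into exactly the solitons indexed by $J$, with parameters within $C\delta$ of $(0,v_j)$.

\emph{Step 3: Case~\eqref{eq:R}.} Apply Step 1 to
\[
\Gamma_b=\sum_jb_jg_j(Y_0^++Y_0^-)=\sum_j2b_jg_j(Y,0).
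\]
Again $a(0)=b+O(\delta^2)$ when $|y_1-y_2|$ is large. The resulting solution is even in time, so it resolves into two solitons in both directions.
\end{proof}

\section{Properties of the linearized flow}\label{sec:linear}

Fix $\rho(x)=e^{-\alpha\langle x\rangle}$. We take $\alpha>0$ so small that the following are $O(\rho^4)$, together with the finitely many derivatives that we use: the vectors $Y^\pm_{v_j}$, and the profiles $\Phi_{\omega,v}$ for $(\omega,v)$ near $(0,v_j)$. For a path $y(t)$ we write $\rho_y=\rho(x-y(t))$.

\subsection{Free waves along timelike paths}

\begin{lemma}\label{lem:kernel}
For $g=(\theta,y)$ and $\tau\in\R$ we have $\|\rho\,gS(\tau)\rho\|_{\cH\to\cH}\le C\langle|\tau|-|y|\rangle^{-5/4}$.
\end{lemma}

\begin{proof}
We may assume that $\tau\ge0$ and that $\sigma=\big|\tau-|y|\big|$ is large. Truncating both weights smoothly to $|x|\le\sigma/4$ costs an exponentially small error. If $\tau<|y|$, the truncated operator vanishes by finite speed of propagation.

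If $\tau>|y|$, we use the retarded fundamental solution
\begin{equation}\label{eq:fundamental}
\mathcal E(t,x)=\frac{\delta(t-|x|)}{4\pi|x|}-\mathbf 1_{|x|<t}\frac{J_1(s)}{4\pi s},\qquad s=\sqrt{t^2-|x|^2}.
\end{equation}
Only its values for $|x|\le\tau-\sigma/2$ are involved. There $s^2\ge\tau\sigma/2$, so
\[
|\mathcal E|+|\nabla_{t,x}\mathcal E|\le C(s^{-3/2}+\tau s^{-5/2})\le C\sigma^{-5/4}.
\]
For a free wave, $u$, $\nabla u$ and $u_t$ are sums of convolutions of $\mathcal E$ or $\nabla_{t,x}\mathcal E$ with $u(0)$, $\nabla u(0)$ or $u_t(0)$. Here one uses $\partial_t^2\mathcal E=(\Delta-1)\mathcal E$. The lemma follows from the Hilbert--Schmidt bound.
\end{proof}

Let $y,y'$ be paths with speeds at most $\bar v<1$, and put
\begin{equation}\label{eq:sigma}
\sigma(t,s)=|t-s|-|y(t)-y'(s)|.
\end{equation}
On each side of the diagonal, $\sigma$ is monotone in $t$ and in $s$, with slope at least $1-\bar v$ in absolute value. By Schur's test, an even, decreasing, integrable function of $\sigma$ is the kernel of a bounded operator on $L^2_t$. Its norm is at most a constant times the integral of the function.

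\begin{lemma}\label{lem:free}
If $\partial_t\Xi=A\Xi+F+\rho_{y'}G$ on $[0,T]$ and $\Xi(0)=0$, then
\[
\|\Xi\|_{L^\infty\cH}+\|\xi\|_{L^3L^6}+\|\rho_y\Xi\|_{L^2\cH}\le C\big(\|F\|_{L^1\cH}+\|G\|_{L^2\cH}\big),
\]
where $C$ depends only on $\bar v$ and $\alpha$. If $T=+\infty$ and the right-hand side is finite, then $S(-t)\Xi(t)$ converges in $\cH$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:kernel} and Schur's test bound the contribution of $G$ to the third norm.

Consider the operator $\mathcal T$ which sends $U$ to $\rho_y$ times the second component of $S(t)U$. The kernel of $\mathcal T\mathcal T^*$ is an entry of $\rho_{y(t)}S(t-s)\rho_{y(s)}$, so $\mathcal T$ is bounded from $\cH$ to $L^2_{t,x}$. Applying this also to $A^{-1}U$ and $A^{-1}\nabla U$, we obtain
\[
\|\rho_yS(t)U\|_{L^2\cH}\le C\|U\|.
\]
Together with~\eqref{eq:strichartz} and Minkowski's inequality, this treats $F$.

By duality, $\|\int_{\mathcal I}S(-s)\rho_{y'}G\,ds\|\le C\|G\|_{L^2(\mathcal I,\cH)}$ for every interval $\mathcal I$. This gives the bound in $L^\infty\cH$ and the convergence. The bound in $L^3L^6$ then follows from~\eqref{eq:strichartz} and the Christ--Kiselev lemma~\cite{CK}.
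\end{proof}

\subsection{One soliton}

We move the discrete spectrum to the left half-plane by setting
\[
\cV_v=B_v-2\nu\,\Pi_v,\qquad K_v(\tau,g)=\rho^{-1}\cV_v\,gS(\tau)\rho.
\]
The operator $\rho^{-1}\cV_v\rho^{-1}$ is compact on $\cH$, and $\rho^{-1}\cV_v$ is bounded from $X^6$ to $\cH$. We record three properties of $K_v$.
\begin{itemize}
\item[(K1)] For $g=(\theta,y)$, the operator $K_v(\tau,g)$ is compact, with norm at most $C\langle\tau-|y|\rangle^{-5/4}$.
\item[(K2)] $K_v$ is uniformly continuous in $(\tau,g)$ for the operator norm.
\item[(K3)] $\sup_g\|K_v(\tau,g)\|\to0$ as $\tau\to+\infty$.
\end{itemize}
The first is Lemma~\ref{lem:kernel}. The second holds because $\rho^{-1}\cV_v$ is compact and $gS(\tau)$ is a strongly continuous unitary group. For the third, approximate $\rho^{-1}\cV_v$ by finite rank operators built on Schwartz functions $Z$, and use that $S(-\tau)Z\to0$ in $W^{1,\infty}$.

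For a soliton moving with constant velocity, the relevant kernel is
\[
K_v^0(\tau)=K_v(\tau,(0,-v\tau))=\rho^{-1}\cV_v\,e^{\tau(A+v\cdot\nabla)}\rho.
\]
Its norm is integrable on $\R_+$ by (K1).

\begin{lemma}\label{lem:inverse}
There is $C$ such that for all $T>0$ and all $Z\in L^2([0,T],\cH)$,
\[
\|Z\|_{L^2\cH}\le C\Big\|Z(t)-\int_0^tK_v^0(t-s)Z(s)\,ds\Big\|_{L^2\cH}.
\]
\end{lemma}

\begin{proof}
We separate real and imaginary parts and complexify. The Laplace transform $\hat K(z)=\int_0^\infty e^{-z\tau}K_v^0(\tau)\,d\tau$ is compact and continuous for $\Re z\ge0$. It is holomorphic for $\Re z>0$ and tends to $0$ at infinity. It suffices to show that $1-\hat K(z)$ is injective for $\Re z\ge0$. Its inverse is then bounded and holomorphic, and by the Paley--Wiener theorem it defines a bounded causal operator on $L^2(\R_+,\cH)$.

Let $Z=\hat K(z)Z$. The integral
\[
\Psi=\int_0^\infty e^{-z\tau}e^{\tau(A+v\cdot\nabla)}\rho Z\,d\tau
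\]
converges in $\rho^{-1}\cH$, and in $\cH$ if $\Re z>0$. We have $\cV_v\Psi=\rho Z$, and therefore $(z-\cL_v+2\nu\Pi_v)\Psi=0$. Applying $\Pi_v$ gives $(z+2\nu-\cL_v)\Pi_v\Psi=0$. The spectrum of $\cL_v$ on the range of $\Pi_v$ is $\{0,\nu_v\}$, so $\Pi_v\Psi=0$ and $\rho Z=B_v\Psi$.

Let $\psi$ be one of the two scalar parts of the first component of $\Psi$, and let $V=3Q^2$ or $V=Q^2$ accordingly. We have just shown that $\phi=e^{zt}\psi(x-vt)$ satisfies
\[
\phi=\mathcal E*\big(V(\Lambda_v(x-vt))\,\phi\big).
\]
By~\eqref{eq:fundamental}, this space-time convolution converges absolutely almost everywhere.

Now $\mathcal E$ is Lorentz invariant. In the rest frame $(t',x')$ of the soliton we have $\phi=e^{\lambda t'}\tilde\psi(x')$, with $\lambda=\gamma z$ and $\tilde\psi(x')=e^{\lambda v\cdot x'}\psi(\Lambda_v^{-1}x')$. Hence
\begin{equation}\label{eq:LS}
\tilde\psi=\frac{e^{-\sqrt{1+\lambda^2}\,|x'|}}{4\pi|x'|}*(V\tilde\psi).
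\end{equation}

If $\Re\lambda=0$, then $V\tilde\psi$ decays exponentially. So $\tilde\psi$ is zero, an eigenfunction, a threshold resonance, or an outgoing or incoming solution, at the energy $-\lambda^2\ge0$.

If $\Re\lambda>0$, then $e^{-b\cdot x'}\tilde\psi\in L^2$ for $b=(\Re\lambda)v$. Since $\Re\sqrt{1+\lambda^2}>\Re\lambda$, the convolution in~\eqref{eq:LS} is bounded on $e^{sb\cdot x'}L^2$ for all $s\in[0,1]$. Multiplication by $V$ lowers $s$ by a fixed amount. After finitely many iterations, $\tilde\psi\in L^2$.

In both cases, the Spectral Property leaves only the modes $\nabla Q$ and $iQ$ with $\lambda=0$, and $Y$ with $\lambda=\nu$. Thus $\Psi$ lies in the range of $\Pi_v$. Since $\Pi_v\Psi=0$, we get $\Psi=0$ and $Z=0$.
\end{proof}

\subsection{Several solitons}

Given paths $\tilde g_j=(\tilde\theta_j,\tilde y_j)$ on $[0,T]$, we write $\rho_j=\rho_{\tilde y_j}$ and
\[
\|\Xi\|_{\mathcal X}=\|\Xi\|_{L^\infty\cH}+\|\xi\|_{L^3L^6}+\sum_j\|\rho_j\Xi\|_{L^2\cH}.
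\]

\begin{proposition}\label{prop:linear}
There exist $\delta_1,C>0$, depending only on the $v_j$, with the following property. Assume that $|\partial_t\tilde\theta_j|+|\partial_t\tilde y_j-v_j|\le\delta_1$ and $|\tilde y_j-\tilde y_k|\ge1/\delta_1$ for $j\ne k$ on $[0,T]$. If
\[
\partial_t\Upsilon=A\Upsilon+\sum_j\tilde g_j\cV_{v_j}\tilde g_j^{-1}\Upsilon+F+\sum_j\rho_jG_j,
\]
then
\[
\|\Upsilon-S(t)\Upsilon(0)\|_{\mathcal X}\le C\mathcal K,\qquad\mathcal K:=[\Upsilon(0)]+\|F\|_{L^1\cH}+\sum_j\|G_j\|_{L^2\cH}.
\]
\end{proposition}

\begin{proof}
Put $Z_j=\rho^{-1}\cV_{v_j}\tilde g_j^{-1}\Upsilon$. By Lemma~\ref{lem:free}, it suffices to prove that $\|Z_j\|_{L^2\cH}\le C\mathcal K$. Duhamel's formula gives
\[
Z_j(t)=H_j(t)+\sum_k\int_0^tK_{v_j}\big(t-s,\tilde g_j(t)^{-1}\tilde g_k(s)\big)Z_k(s)\,ds.
\]
Here $H_j$ collects the contributions of $\Upsilon(0)$, $F$ and the $G_k$. By the definition of $[\,\cdot\,]$ and Lemma~\ref{lem:free}, $\|H_j\|_{L^2\cH}\le C\mathcal K$. Write $\tau=t-s$, and let $o(1)$ refer to $\delta_1\to0$.

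Let $k\ne j$, and define $\sigma$ by~\eqref{eq:sigma} with the paths $\tilde y_j,\tilde y_k$. Then $\sigma\le2\tau-1/\delta_1$, so either $\tau\ge1/(4\delta_1)$ or $|\sigma|\ge1/(2\delta_1)$. By (K1) and (K3), the kernel has norm at most $\min(o(1),C\langle\sigma\rangle^{-5/4})$. By Schur's test, the corresponding operator has norm $o(1)$ on $L^2\cH$.

Let $k=j$. The element $\tilde g_j(t)^{-1}\tilde g_j(s)$ is within $\delta_1\tau$ of $(0,-v_j\tau)$. By (K1), the difference between the kernel and $K_{v_j}^0(\tau)$ is at most $C\langle\tau\rangle^{-5/4}$. By (K2), it is $o(1)$ for bounded $\tau$. So this difference also gives an operator of norm $o(1)$.

Lemma~\ref{lem:inverse} now yields $\|Z_j\|_{L^2\cH}\le C\mathcal K+o(1)\sum_k\|Z_k\|_{L^2\cH}$. The claim follows for $\delta_1$ small.
\end{proof}

\subsection{The unstable manifold}

\begin{proof}[Proof of Proposition~\ref{prop:orbits}]
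On the kernel of $\Pi_v$ the operators $B_v$ and $\cV_v$ coincide. Proposition~\ref{prop:linear}, with $N=1$ and $\tilde g_1=(0,vt)$, shows that $e^{t\cL_v}$ is bounded there for $t\ge0$. On $\mathcal Z_v$ it grows at most linearly. Hence, with $PU=a_v(U)Y_v^+$,
\[
\|e^{t\cL_v}(1-P)\|\le C\langle t\rangle\qquad(t\ge0).
\]

For a solution $W$, the function $Z(t)=W(t,\cdot+vt)-\Phi_v$ solves $\partial_tZ=\cL_vZ+\mathcal Q(Z)$, where $\mathcal Q$ is smooth on $\cH$ and vanishes to second order. Let $0<\mu<\nu_v$. If $Z=O(e^{\mu t})$ as $t\to-\infty$, then for $t\le0$, with $b=a_v(Z(0))$,
\[
Z(t)=be^{\nu_vt}Y_v^++\int_{-\infty}^te^{(t-s)\cL_v}(1-P)\mathcal Q(Z(s))\,ds-\int_t^0e^{\nu_v(t-s)}P\mathcal Q(Z(s))\,ds.
\]
For small $b$, the right-hand side is a contraction on a small ball for the norm $\sup_{t\le0}e^{-\mu t}\|Z(t)\|$. Its fixed point gives the curve $\mathcal W_v(b)$ of (ii), which does not depend on $\mu$.

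Every exponentially convergent solution lies on this curve for large negative times, and along the curve $\partial_tb=\nu_vb+O(b^2)$. So, up to translation along the line $x=vt$, there are exactly two such solutions other than the soliton. By Lemma~\ref{lem:boost} in the Appendix, one of them blows up and the other scatters. This proves (i).
\end{proof}

\section{Modulation Theory}\label{sec:modulation}

Assume~\eqref{eq:O} or~\eqref{eq:R} with $\eps$ small. The pairings of $\Gamma$ with the derivatives of $\Phi(p)$ are $O([\Gamma])$. The matrix $\Omega(\partial_k\Phi,\partial_l\Phi)$ is invertible, and different solitons are far apart. The implicit function theorem therefore gives locally unique parameters $\tilde p_j(0)$ satisfying~\eqref{eq:decomposition} and~\eqref{eq:initial}. In particular $\|\Upsilon(0)-\Gamma\|\le C\eps$.

Set
\[
d=\sum_j\big(|\tilde\omega_j|+|\tilde v_j-v_j|\big).
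\]
In the same way, the decomposition extends in time as long as
\begin{equation}\label{eq:small}
\|\Upsilon\|_{X^4}+d+1/D\ \text{ is small.}
\end{equation}
Its parameters are $\mathcal C^1$ in time and continuous in $\Gamma$. In case~\eqref{eq:R}, local uniqueness and invariance under conjugation give $\tilde\omega_j=0$ and $\tilde\theta_j=\theta_j$.

Let $\tilde R_j$ be the first component of $\Phi(\tilde p_j)$, and let $m_j=\partial_t\tilde p_j-\Theta(\tilde p_j)$. The equation for $\Upsilon$ is
\begin{equation}\label{eq:Upsilon}
\partial_t\Upsilon=A\Upsilon+\sum_jB(\tilde p_j)\Upsilon+F,\qquad F=(0,\mathcal N)-\sum_jm_j\cdot\partial_p\Phi(\tilde p_j),
\end{equation}
where
\[
\mathcal N=f\Big(\sum_j\tilde R_j+\upsilon\Big)-\sum_jf(\tilde R_j)-\sum_jf'(\tilde R_j)\upsilon.
\]
We measure the errors by
\[
q=\sum_j\|\rho_j\upsilon\|_6^2+\|\upsilon\|_6^3,\qquad\ell=\sum_j\|\rho_j^2\Upsilon\|_{X^4},
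\]
and the interactions by a quantity $I$. In case~\eqref{eq:O} we take $I=e^{-\alpha D}$. In case~\eqref{eq:R} we write $R_j=|\tilde R_j|$ and take
\[
I=I_1+I_2,\qquad I_1=\int R_1^3R_2,\qquad I_2=\int R_2^3R_1.
\]

\begin{lemma}\label{lem:modulation}
As long as~\eqref{eq:small} holds,
\begin{gather}
\|F\|\le C(I+q),\qquad\sum_j|m_j|\le C\big(I+\min(q,\|\Upsilon\|_{X^4}^2)\big),\label{eq:mod}\\
|\partial_ta_j-\nu_ja_j|\le C\big(I+\min(q,\|\Upsilon\|_{X^4}^2)+d\,\ell\big).\label{eq:mod-a}
\end{gather}
\end{lemma}

\begin{proof}
Differentiate in time the condition $\Omega(\Upsilon,Z)=0$, where $Z=\partial_k\Phi(\tilde p_j)$. By~\eqref{eq:tangent}, the antisymmetry of $A+B(\tilde p_j)$ and the orthogonality conditions, the terms linear in $\Upsilon$ which come from the $j$-th soliton cancel. There remains
\begin{equation}\label{eq:system}
\sum_lm_l\cdot\Omega(\partial_p\Phi(\tilde p_l),Z)-m_j\cdot\Omega(\Upsilon,\partial_p\partial_k\Phi(\tilde p_j))=\Omega\Big((0,\mathcal N)+\sum_{l\ne j}B(\tilde p_l)\Upsilon,\,Z\Big).
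\end{equation}
Under~\eqref{eq:small}, this is a uniformly invertible system for the $m_l$. We have
\[
|\mathcal N|\le C\sum_{j\ne l}|\tilde R_j||\tilde R_l|\big(|\tilde R_j|+|\upsilon|\big)+C\sum_j|\tilde R_j||\upsilon|^2+C|\upsilon|^3.
\]
The last two terms are $O(q)$ in $L^2$. Their pairings with $Z$ are also $O(\|\upsilon\|_4^2)$.

It remains to bound the terms involving two different solitons. In case~\eqref{eq:O} they are all $O(e^{-\alpha D})$. In case~\eqref{eq:R} we use that $Q(r)\sim Cr^{-1}e^{-r}$ and that the $\tilde v_j$ are small. This gives
\begin{equation}\label{eq:tails}
R_2(\tilde y_1+x)\le Ce^{3|x|/2}R_2(\tilde y_1),\qquad I_1\ge C^{-1}R_2(\tilde y_1),\qquad e^{-1.1D}\le I\le e^{-0.9D},
\end{equation}
and likewise with the indices exchanged. Thus $\|R_1^2R_2\|_2+\|R_1R_2^2\|_2\le CI$. By Young's inequality, the terms which involve both solitons and $\upsilon$ are bounded by
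\begin{equation}\label{eq:cross}
Ce^{-0.9D}\min(\|\upsilon\|_4,\|\upsilon\|_6)\le Ce^{-1.35D}+C\min(\|\upsilon\|_4^2,\|\upsilon\|_6^3).
\end{equation}
This proves~\eqref{eq:mod}.

The function $\tilde g_j^{-1}\Upsilon$ evolves by $\cL_{v_j}$, up to three kinds of terms:
\begin{itemize}
\item the transport and phase terms $(\partial_t\tilde y_j-v_j)\cdot\nabla-i\partial_t\tilde\theta_j$, of size $O(d+|m_j|)$;
\item the difference $\tilde g_j^{-1}B(\tilde p_j)\tilde g_j-B_{v_j}$, of size $O(d)$;
\item the terms $F$ and $B(\tilde p_l)\Upsilon$ with $l\ne j$.
\end{itemize}
Pair this equation with $Y_{v_j}^-$. The first two kinds contribute $O((d+|m_j|)\ell)$, and the third is bounded as above. This gives~\eqref{eq:mod-a}.
\end{proof}

\section{Uniform Estimates}\label{sec:uniform}

We now prove Proposition~\ref{prop:uniform}. Let $\delta_2$ be small with respect to $\delta_1$ and $c$. The constants $\delta_0$ and then $\eps_0$ are chosen much smaller still. On an interval $[0,t]$ put
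\[
\mathsf m=\eps+\|\Upsilon-S(\cdot)\Upsilon(0)\|_{\mathcal X([0,t])}.
\]

\begin{BA}
The solution and its decomposition exist on $[0,t]$, and on this interval
\begin{equation}\label{eq:BA}
\mathsf m+d+1/D\le\delta_2.
\end{equation}
\end{BA}

Since $[\Upsilon(0)]\le C\eps$ and $\cH\subset X^4\cap X^6$, we have on $[0,t]$
\begin{equation}\label{eq:norms}
\|\Upsilon\|_{L^\infty X^4}+\|\ell\|_{L^2\cap L^\infty}\le C\mathsf m,\qquad\|q\|_{L^1}\le C\mathsf m^2.
\end{equation}
In particular, \eqref{eq:small} holds.

\subsection{Interactions}

\begin{lemma}\label{lem:interaction}
Under~\eqref{eq:BA} we have $\|I\|_{L^1}\le C(\eps+\mathsf m^2)$ and $\|I\|_{L^\infty}\le C\mathsf m^2$.
\end{lemma}

\begin{proof}
In case~\eqref{eq:O}, \eqref{eq:mod} gives $|\partial_t\tilde y_j-v_j|\le d+|m_j|$, which is small with respect to $c$. This proves the first part of~\eqref{eq:distance}, and both norms of $I$ are $O(\eps^2)$.

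In case~\eqref{eq:R} we use the repulsion between the two solitons. Let $o(1)$ refer to $\delta_2\to0$, and put
\[
e=(\tilde y_1-\tilde y_2)/D,\qquad\beta=\tilde v_1-\tilde v_2,\qquad\mu=\|\partial_{x_1}Q\|_2^2.
\]
By~\eqref{eq:tails}, the limit $Q'/Q\to-1$ and dominated convergence,
\begin{equation}\label{eq:force}
\int R_1^3\nabla R_2=-I_1(e+o(1)),\qquad\int R_2^3\nabla R_1=I_2(e+o(1)).
\end{equation}

Take $Z=\partial_y\Phi(\tilde p_1)$ in~\eqref{eq:system}. At zero velocity, $\partial_y\Phi=(-\nabla Q,0)$ and $\partial_v\Phi=(0,-\nabla Q)$. The left-hand side is therefore $-\mu\,\partial_t\tilde v_1+o(1)\sum_l|m_l|$. The leading term of $\mathcal N$ is $-3R_1^2R_2$. By~\eqref{eq:cross}, and since $\int R_1^2R_2^2=o(I)$, the right-hand side is
\[
-3\int R_1^2R_2\nabla R_1+o(I)+O(q)=\int R_1^3\nabla R_2+o(I)+O(q).
\]
The second soliton is treated in the same way. With~\eqref{eq:mod} and~\eqref{eq:force}, we obtain
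\begin{equation}\label{eq:newton}
\mu\,\partial_t\beta=Ie+o(I)+O(q),\qquad\partial_t(\tilde y_1-\tilde y_2)=\beta+O(I+q).
\end{equation}

Since $|\beta|^2\ge(e\cdot\beta)^2$, it follows that $\partial_t(e\cdot\beta)\ge I/(2\mu)-Cq$. With $\mathsf e=\sup_{[0,t]}(|\beta|+\sqrt I)$, this gives
\begin{equation}\label{eq:I-L1}
\|I\|_{L^1}\le C(\mathsf e+\mathsf m^2).
\end{equation}

Next, $I$ is a function of $\tilde y_1-\tilde y_2$, $\tilde v_1$ and $\tilde v_2$. Its gradient in the first variable is $-Ie+o(I)$ by~\eqref{eq:force}. Its gradient in the velocities is $O(DI)$, which is $o(\sqrt I)$. By~\eqref{eq:newton} and~\eqref{eq:mod},
\[
\Big|\partial_t\Big(\frac\mu2|\beta|^2+I\Big)\Big|\le\mathsf e\,\big(o(1)I+Cq\big).
\]
Integrating and using~\eqref{eq:I-L1}, we find $\mathsf e^2\le C\eps^2+o(1)\,\mathsf e^2+C\mathsf e\,\mathsf m^2$. Hence $\mathsf e\le C(\eps+\mathsf m^2)$, and both estimates follow.
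\end{proof}

\subsection{Bootstrap}

\begin{proof}[Proof of Proposition~\ref{prop:uniform}]
Assume~\eqref{eq:BA}. By Lemmas~\ref{lem:modulation} and~\ref{lem:interaction} and by~\eqref{eq:norms},
\begin{equation}\label{eq:sources}
\|F\|_{L^1\cH}+\sum_j\|m_j\|_{L^1}+\|d\|_{L^\infty}\le C(\eps+\mathsf m^2),\qquad\sum_j\|m_j\|_{L^\infty}\le C\mathsf m^2.
\end{equation}
In particular, the paths $\tilde g_j$ satisfy the assumptions of Proposition~\ref{prop:linear}.

By~\eqref{eq:mod-a}, the function $\partial_ta_j-\nu_ja_j$ is $O(\eps+\mathsf m^2)$ in $L^1+L^2$. Integrating this equation backward from time $t$, we get
\begin{equation}\label{eq:a-L2}
\|a\|_{L^2([0,t])}\le C\big(|a(t)|+\eps+\mathsf m^2\big).
\end{equation}

We now put~\eqref{eq:Upsilon} in the form required by Proposition~\ref{prop:linear}. This amounts to taking
\[
\rho_jG_j=\big(B(\tilde p_j)-\tilde g_jB_{v_j}\tilde g_j^{-1}\big)\Upsilon+2\nu\,\tilde g_j\Pi_{v_j}\tilde g_j^{-1}\Upsilon.
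\]
The first term contributes $O(d\,\ell)$ to $\|G_j\|$. The orthogonality conditions hold at $(\tilde\omega_j,\tilde v_j)$, which is within $d$ of $(0,v_j)$. So $\Pi^0_{v_j}\tilde g_j^{-1}\Upsilon=O(d\,\ell)$, and $\|G_j\|\le C(|a_j|+d\,\ell)$.

Proposition~\ref{prop:linear}, together with~\eqref{eq:norms}, \eqref{eq:sources} and~\eqref{eq:a-L2}, gives $\mathsf m\le C(\eps+|a(t)|+\mathsf m^2)$. Since $\mathsf m\le\delta_2$, we conclude that
\begin{equation}\label{eq:key}
\mathsf m\le C(\eps+|a(t)|).
\end{equation}

Estimate~\eqref{eq:uniform} follows from~\eqref{eq:key} and~\eqref{eq:sources}. Estimate~\eqref{eq:ode} follows from~\eqref{eq:mod-a}, whose right-hand side is $O(\mathsf m^2)$. The second part of~\eqref{eq:distance} follows from Lemma~\ref{lem:interaction} and~\eqref{eq:tails}.

As long as $|a|\le\delta_0$, these bounds improve~\eqref{eq:BA} by a factor $2$ and keep $\|U\|$ bounded. By continuity, the solution, its decomposition and the estimates extend up to the first time $T$ at which $|a|=\delta_0$, or for all times if there is none.

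Assume finally that $T=+\infty$. Then $m_j\in L^1(\R_+)$. So $(\tilde\omega_j,\tilde v_j)$ has a limit $(\omega_j^+,v_j^+)$, and $\tilde y_j(t)/t\to v_j^+$. We also have $D\to\infty$. In case~\eqref{eq:O} this is~\eqref{eq:distance}. In case~\eqref{eq:R} it holds because $D$ is Lipschitz and $e^{-1.1D}\le I\in L^1$.

In~\eqref{eq:Upsilon} we have $F\in L^1\cH$ and $\rho_j^{-1}B(\tilde p_j)\Upsilon\in L^2\cH$. By Lemma~\ref{lem:free}, $S(-t)\Upsilon(t)$ converges in $\cH$. This proves~\eqref{eq:resolution}.
\end{proof}

\appendix

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:apriori}]
Let $z=1+\|u\|_2^2$ and $E=E(U)$. The equation gives
\[
z''=6\|u_t\|_2^2+2\|u\|_{H^1}^2-8E,\qquad(z')^2\le4z\|u_t\|_2^2.
\]
So $h=z'/z$ satisfies $h'\ge\frac12h^2-8|E|$. Since $h$ is finite up to time $T+1$, it is bounded above on $[0,T]$ in terms of $E$. Hence $z$ and $z'$ are bounded above on $[0,T]$ by $C(M,T)$, and
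\[
2\int_0^T\|U\|^2\,dt\le z'(T)-z'(0)+8|E|T\le C(M,T).
\]
By Sobolev's inequality, $\partial_t\|U\|^2\le2\|u\|_6^3\|u_t\|_2\le C\|U\|^4$. Gronwall's lemma gives the bound.

For the second statement, let $T$ be the blow-up time of $W$. If infinitely many $U_n$ were global, they would be uniformly bounded on $[0,T]$. Their weak limit $W$ would then be bounded on $[0,T)$, which is false.
\end{proof}

\begin{lemma}\label{lem:boost}
For every $|v|<1$ there are solutions $W_v^\pm$ such that $W_v^\pm(t)-\Phi_v(\cdot-vt)$ tends to $0$ exponentially in $\cH$ as $t\to-\infty$. The solution $W_v^+$ blows up in finite positive time, and $W_v^-$ scatters.
\end{lemma}

\begin{proof}
\emph{Step 1: Spatial decay of $W^\pm$.} We look for solutions $Q+\sum_{n\ge1}(\pm e^{\nu t})^nY_n$ with $Y_1=Y$. For $n\ge2$, the equation expresses $(L_++n^2\nu^2)Y_n$ as a sum of products of $Q$ and the preceding terms. These operators have uniformly bounded inverses on the algebra $e^{-\kappa\langle x\rangle}H^5$, if $\kappa>0$ is small. By the method of majorants, the two series converge for large negative $t$.

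We saw in the proof of Proposition~\ref{prop:orbits} that there are only two nontrivial exponentially convergent orbits. So the series represent $W^\pm$. After a time translation,
\[
|\partial_{t,x}^k(w^\pm-Q)|\le Ce^{\nu t-\kappa|x|}\qquad\text{for }t\le0,\ |k|\le2.
\]

Fix $\bar v\in(|v|,1)$ and a large $R$. A point with $0\le t\le\bar v|x|-R$ is influenced only by the data in $\{|x'|\ge(1-\bar v)|x|\}$. These data are exponentially small in $H^5\times H^4$, and small data give global solutions which stay small in this norm. By finite speed of propagation, $w^\pm$ extends to a $\mathcal C^2$ solution on $\mathcal D=\{t\le\bar v|x|-R\}$. For some $\kappa'>0$,
\begin{equation}\label{eq:exterior}
|\partial_{t,x}^k(w^\pm-Q)|\le Ce^{-\kappa'(|t|+|x|)}\qquad\text{on }\mathcal D,\ |k|\le2.
\end{equation}
The same bound holds for the higher derivatives, since the argument works in every $H^s$.

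\emph{Step 2: Lorentz transform.} Put $w_v^\pm(t,x)=w^\pm(t',x')$, where $t'=\gamma(t-v\cdot x)$ and $x'=\Lambda_v(x-vt)$. A slice of constant $t$ is the hyperplane $t'=t/\gamma-v\cdot x'$. It lies in $\mathcal D$ for $t\le-\gamma R$, and for every $t$ it lies in $\mathcal D$ up to a bounded set. By~\eqref{eq:exterior}, $W_v^\pm$ is a smooth finite energy solution for large negative $t$, with the required convergence.

The solution $w^-$ is smooth and global, so $W_v^-$ is a global finite energy solution. Since $w^-$ scatters, it belongs to $L^4(\{t'\ge0\})$. With~\eqref{eq:exterior}, this gives $w_v^-\in L^4(\{t\ge0\})$. A finite $L^4_{t,x}$ norm implies scattering in $\cH$, by the Strichartz estimate in $L^4W^{1/2,4}$ and the bound $\|f(u)\|_{W^{1/2,4/3}}\le C\|u\|_4^2\|u\|_{W^{1/2,4}}$.

Suppose that $W_v^+$ were global. It would be a $\mathcal C^2$ solution on $\R^{1+3}$, and so would its inverse Lorentz transform. By uniqueness in light cones, the latter agrees with $w^+$ on $\mathcal D$ and before the blow-up time of $w^+$. Together with~\eqref{eq:exterior}, this would bound $\|W^+(t')\|$ up to the blow-up time. This is a contradiction.
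\end{proof}

\end{document}
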